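# Universal Toda brackets determine the triangulated category of modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a ring spectrum whose homotopy ring $\Lambda$ is concentrated in degrees divisible by $n$. Sagave's universal Toda bracket of $R$ determines the $(n+2)$-fold Toda brackets between free modules and the first realizability obstruction. We lift it to a class that determines the entire triangulated category of $R$-modules, including all higher triangles, whenever $\Lambda$ has global dimension less than $2n$. The bound is optimal for every $n$, and for $n\ge2$ Sagave's class alone does not suffice. In global dimension less than $n$ the triangulated category depends only on $\Lambda$. In particular, the homotopy category of $KU$-modules is triangulated equivalent to the derived category of $\mathbb Z[u^{\pm1}]$, which solves a problem of Patchkoria.

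## 1. Introduction

Ring spectra are $\mathbb E_1$-rings and modules are right modules. We write $\mathcal D(R)$ for the homotopy category of $\mathrm{Mod}_R$. A graded ring $\Lambda$, viewed as a dg ring with zero differential, gives a ring spectrum $H\Lambda$, and $\mathcal D(H\Lambda)$ is the derived category $\mathcal D(\Lambda)$ of dg modules [Sh]. We call $\Lambda$ *$n$-sparse* if it is concentrated in degrees divisible by $n$. For $n=1$ this is no condition. Projective and global dimensions refer to graded modules. The notation $\pi_*R=\Lambda$ includes a chosen isomorphism.

### Previous results

Let $\pi_*R=\Lambda$ be $n$-sparse, of global dimension $d$.

Following work of Benson, Krause and Schwede [BKS] on dg algebras, Sagave [S, Theorem 8.1] constructed a Mac Lane cohomology class
$$\gamma_R\in \mathrm{HML}^{n+2,-n}_{n\text{-sp}}(\Lambda).$$
It determines the $(n+2)$-fold Toda brackets of complexes of finitely generated free $n$-sparse modules. It also determines the first realizability obstruction of every module that has a resolution by such modules.

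Baues and Muro [BM] refined universal triple Toda brackets to take the suspension into account. Jasso and Muro [JM] showed that universal Massey products determine certain dg algebras over perfect fields with self-injective cohomology.

The best general comparison theorem for module spectra is that of Patchkoria and Pstrągowski [PP, Theorem 8.2], a case of Franke's conjecture. If $d<n$, then $\mathrm{Mod}_R$ and $\mathrm{Mod}_{H\Lambda}$ have equivalent homotopy $(n-d)$-categories. In particular $\mathcal D(R)\simeq\mathcal D(\Lambda)$ as categories.

Less is known about triangulated equivalence. The general arguments use diagram categories of positive dimension and need at least $d\le n-2$; see [P1], [P2] and [PP, Remark 7.61]. They do not cover $KU$, where $n=2$ and $d=1$. Patchkoria [P1] proved $\mathcal D(KU_{(p)})\simeq\mathcal D(\pi_*KU_{(p)})$ as triangulated categories for odd $p$, and posed the $2$-local and integral cases as open problems. Recently Rizzardo, Symons and Van den Bergh [RSV] obtained triangulated equivalences of a similar kind for $A_\infty$-algebras over a field that are formal to a sufficiently high order.

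### New results

Let $T=(T_1\to\dots\to T_k)$ be a diagram in $\mathrm{Mod}_R$. Put $T_0=0$ and $T_{ab}=\operatorname{cofib}(T_a\to T_b)$ for $0\le a<b\le k$. Let $\Delta(T)$ be the diagram in $\mathcal D(R)$ formed by these objects and the canonical maps
$$T_{ab}\to T_{a'b'}\quad(a\le a',\ b\le b'),\qquad\quad T_{bc}\to\Sigma T_{ab}\quad(a<b<c).$$
A *distinguished $k$-triangle* is a diagram isomorphic to some $\Delta(T)$; compare [GS]. For $k=2$ these are the distinguished triangles, and for $k=3$ the standard octahedra.

Call $T$ and $\Delta(T)$ *$d$-bounded* if the kernel, image and cokernel of $\pi_*T_a\to\pi_*T_b$ have projective dimension $\le d$ for all $1\le a\le b\le k$. Let $\mathcal D_{\le d}(R)$ be the full subcategory of modules $X$ with $\operatorname{pd}\pi_*X\le d$. A $d$-bounded $\Delta(T)$ lies in $\mathcal D_{\le d}(R)$.

**Definition.** Ring spectra $R,R'$ with $\pi_*R=\pi_*R'=\Lambda$ are *$d$-equivalent* if there is an equivalence
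$$F\colon\mathcal D_{\le d}(R)\to\mathcal D_{\le d}(R'),$$
with natural isomorphisms $\pi_*F\cong\pi_*$ and $F\Sigma\cong\Sigma F$, that preserves and reflects $d$-bounded distinguished $k$-triangles for every $k$.

If $\operatorname{gl.dim}\Lambda\le d$, then $F$ is a triangulated equivalence $\mathcal D(R)\simeq\mathcal D(R')$ preserving all higher triangles. It therefore matches Toda brackets of all lengths between arbitrary modules, and realizability obstructions of all orders.

**Theorem A.** *Let $n\ge1$ and let $\Lambda$ be any $n$-sparse graded ring. Each ring spectrum $R$ with $\pi_*R=\Lambda$ has a canonical class $\Gamma_R\in\mathrm{THH}^{n+2,-n}(\Lambda)$ in graded topological Hochschild cohomology, with $\Gamma_{H\Lambda}=0$. It has the following properties.*

1. *There is a homomorphism $\rho\colon \mathrm{THH}^{n+2,-n}(\Lambda)\to\mathrm{HML}^{n+2,-n}_{n\text{-sp}}(\Lambda)$ with $\rho(\Gamma_R)=\gamma_R$ for all $R$.*
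2. *If $\Gamma_R=\Gamma_{R'}$, then $R$ and $R'$ are $d$-equivalent for every $d<2n$. In particular, if $\operatorname{gl.dim}\Lambda<2n$, then $\Gamma_R$ determines $\mathcal D(R)$ as a triangulated category.*
3. *Every $R$ is $d$-equivalent to $H\Lambda$ for $d<n$. In particular, if $\operatorname{gl.dim}\Lambda<n$, then $\mathcal D(R)\simeq\mathcal D(\Lambda)$ as triangulated categories.*
4. *For every $n$, the bounds $2n$ and $n$ are optimal, even for equivalence of the underlying categories. For every $n\ge2$, statement (2) is false in general with $\gamma$ in place of $\Gamma$.*

By (1), $\Gamma_R$ determines everything in Sagave's theorem. Part (2) extends his conclusion to the whole triangulated category, in twice the dimension range of [PP]. Part (3) gives a triangulated equivalence in the full range of [PP].

Parts (2) and (3) come from a theorem with no sparseness hypothesis. Adapting a term of Baues and Blanc [BB], define the *$m$-stem* of $R$ to be the filtered ring spectrum $(\tau_{[j,\,j+m-1]}R)_{j\in\mathbb Z}$; see §2.

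**Theorem B.** *Let $m\ge1$. If $R$ and $R'$ have equivalent $m$-stems, then they are $d$-equivalent for every $d<m$, with respect to the induced isomorphism $\pi_*R\cong\pi_*R'$. The functor $F$ comes from an equivalence of homotopy $(m-d)$-categories.*

**Corollary C.**

1. *There are triangulated equivalences $\mathcal D(KU)\simeq\mathcal D(\mathbb Z[u^{\pm1}])$ and $\mathcal D(KU_{(2)})\simeq\mathcal D(\mathbb Z_{(2)}[u^{\pm1}])$.*
2. *Let $\mathbb Z[\frac12]\subseteq\Bbbk\subseteq\mathbb Q$. If $\pi_*R$ is $\Bbbk[x]$ or $\Bbbk[x,y]$, with generators of even degree, then $\mathcal D(R)\simeq\mathcal D(\pi_*R)$ as triangulated categories.*
3. *If $\pi_*R=\mathbb Z[u]$ with $|u|=2$, then $\mathcal D(R)$ is triangulated equivalent to $\mathcal D(\mathbb Z[u])$ when $\gamma_R=0$, and to $\mathcal D(ku)$ when $\gamma_R\ne0$.*

Part (2) covers $ku[\frac12]$ and $tmf_1(3)[\frac12]$, which lie outside the range of [PP].

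**Method.** Section 2 is an elementary form of the Goerss–Hopkins argument of [PP]. The difficulty is exactness: passing from modules to arrows raises the global dimension by one, and we have no dimension to spare. Recording the homotopy groups of all the cofibres $T_{ab}$ avoids this increase. That idea comes from the universal coefficient theorem for filtered $K$-theory of Bonkat and Meyer–Nest [MN]. We then show that the ring spectrum acting on all these cofibres has an $m$-stem determined by that of $R$.

## 2. Modules over a stem

We use $\infty$-categories [HA], and write $\operatorname{map}$ for mapping spectra and $S$ for the sphere spectrum.

Let $\mathrm{Fil}=\mathrm{Fun}(\mathbb Z^{op},\mathrm{Sp})$, with Day convolution. Its objects are sequences $\cdots\to X^{j+1}\to X^j\to\cdots$. Let $\mathbb S^j$ be the sphere $S^j$ in filtrations $\le j$ and zero above. Then $\mathbb S^0$ is the unit and $\mathbb S^i\otimes\mathbb S^j\simeq\mathbb S^{i+j}$. Put $X[j]=\mathbb S^j\otimes X$.

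We use the diagonal $t$-structure, whose connective part is generated by the $\mathbb S^j$. Its truncations and homotopy objects are
$$(\tau_{\le s}X)^j=\tau_{\le j+s}X^j,\qquad \underline\pi_sX=(\pi_{j+s}X^j)_{j\in\mathbb Z}.$$
Connectivities add under tensor products, and under relative tensor products over connective algebras. The heart is the monoidal category of graded abelian groups. We call its objects *discrete*.

The realization $|X|=\operatorname{colim}X^j$ is symmetric monoidal. On connective objects it has the fully faithful right adjoint $W$, where $(WX)^j=\tau_{\ge j}X$. Call the objects in the image of $W$ *Whitehead*. They are closed under sums, retracts and the shifts $[j]$. There is a unique natural equivalence
$$W(\Sigma X)\simeq(WX)[1]\tag{2.1}$$
that realizes to the identity of $S^1\otimes X$.

The adjunction passes to algebras and modules. Thus a filtered algebra $C$ whose underlying object is Whitehead is equivalent to $W|C|$ as an algebra, and $W\colon\mathrm{Mod}_R\to\mathrm{Mod}_{WR}$ is fully faithful. The functor $W$ preserves sums, and it preserves cofibre sequences that are short exact on homotopy groups.

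Fix $m\ge1$. Put $A=WR$ and $B=\tau_{\le m-1}A$. The algebra $B$ is the *$m$-stem* of $R$, and $\tau_{\le0}B=\Lambda=\pi_*R$. Define
$$\Phi_R\colon\mathrm{Mod}_R\to\mathrm{Mod}_B,\qquad X\mapsto WX\otimes_AB.$$
The structure map $A^{\bullet+1}\to A^\bullet$ is the $1$-connective cover of $A$. Hence
$$\Phi_RX\otimes_B\Lambda\simeq\operatorname{cofib}\big((WX)^{\bullet+1}\to (WX)^\bullet\big)$$
is the discrete $\Lambda$-module $\pi_*X$. In particular $\underline\pi_0\Phi_RX=\pi_*X$.

Let $\mathcal M_d(B)$ be the $\infty$-category of connective $B$-modules $Y$ such that $Y\otimes_B\Lambda$ is discrete of projective dimension $\le d$. It depends only on $B$.

**Proposition 2.1.** *For $d<m$, the functor $\Phi=\Phi_R$ induces an equivalence $\mathcal D_{\le d}(R)\to\operatorname{Ho}\mathcal M_d(B)$. On mapping spaces between these objects it induces isomorphisms on $\pi_i$ for $0\le i<m-d$.*

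*Proof.* We first show that if $\operatorname{pd}\pi_*X\le d$ and $Z$ is an $s$-connective $A$-module, then $\operatorname{map}_A(WX,Z)$ is $(s-d)$-connective.

If $d=0$, then $WX$ is a retract of a sum of modules $A[j]$, and $\operatorname{map}_A(A[j],Z)=\Sigma^{-j}Z^j$ is $s$-connective. If $d>0$, choose a cofibre sequence $X'\to P\to X$ with $P$ free and $\pi_*P\to\pi_*X$ onto. Then $W$ preserves this sequence and $\operatorname{pd}\pi_*X'\le d-1$. The claim follows by induction.

For any $R$-module $X_1$, the fibre of
$$\operatorname{map}_A(WX,WX_1)\to\operatorname{map}_A(WX,WX_1\otimes_AB)=\operatorname{map}_B(\Phi X,\Phi X_1)$$
is $\operatorname{map}_A(WX,WX_1\otimes_A\tau_{\ge m}A)$. By the claim it is $(m-d)$-connective. Since $W$ is fully faithful, this proves the assertion about mapping spaces. In particular $\Phi$ is fully faithful on $\mathcal D_{\le d}(R)$.

We prove essential surjectivity by induction on $d$. Let $Y\in\mathcal M_d(B)$ and $M=\underline\pi_0Y=Y\otimes_B\Lambda$. Choose a surjection from a projective $\Lambda$-module onto $M$, taking an isomorphism if $d=0$. Realize the projective module by a retract $P$ of a free $R$-module. Since $[\Phi P,Y]=\operatorname{Hom}_\Lambda(\pi_*P,M)$, the surjection comes from a map $\Phi P\to Y$. Its fibre $Y'$ is connective, and $Y'\otimes_B\Lambda$ is the discrete module $\ker(\pi_*P\to M)$.

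If $d=0$, then $Y'=0$, since its lowest nonzero homotopy object would survive tensoring with $\Lambda$. If $d>0$, then $Y'\simeq\Phi X'$ for some $X'\in\mathcal D_{\le d-1}(R)$, by induction. By fullness, $Y'\to\Phi P$ comes from a map $i\colon X'\to P$. This map is injective on homotopy groups, so $\Phi(\operatorname{cofib}i)\simeq\operatorname{cofib}\Phi(i)\simeq Y$. ∎

## 3. Exactness: proof of Theorem B

Fix $k\ge1$. Let $J$ be the set of pairs $(a,b)$ with $0\le a<b\le k$, ordered componentwise.

### 3.1. Diagrams as modules

Let $\mathcal P=\mathrm{Fun}(\{1<\dots<k\}^{op},\mathrm{Sp})$, and let $h=(h_1\to\dots\to h_k)$ be the diagram of representable objects. Put $h_0=0$ and $L_{ab}=\operatorname{cofib}(h_a\to h_b)$. Thus $L_{ab}(t)=S$ for $a<t\le b$, with identity transition maps, and $L_{ab}(t)=0$ otherwise. By Yoneda's lemma,
$$\operatorname{map}(L_{ab},L_{a'b'})=\operatorname{fib}\big(L_{a'b'}(b)\to L_{a'b'}(a)\big)\simeq
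\begin{cases}S& a\le a'<b\le b',\\ S^{-1}& a'<a\le b'<b,\\ 0&\text{otherwise.}\end{cases}\tag{3.1}$$
So for $x,y\in J$, the spectrum $\operatorname{map}(L_x,L_y)$ is $S$ or $0$ when $x\le y$, and it is $S^{-1}$ or $0$ when $x\not\le y$.

Put $L=\bigoplus_{x\in J}L_x$ and $N=\operatorname{End}(L)$. Let $e_x\in\pi_0N$ be the projection onto $L_x$, so that $e_yNe_x=\operatorname{map}(L_x,L_y)$.

A diagram $T=(T_1\to\dots\to T_k)$ of $R$-modules extends uniquely to a colimit-preserving functor $T\colon\mathcal P\to\mathrm{Mod}_R$. This functor carries $\Delta(h)$ to $\Delta(T)$. Since $L$ is a compact generator of $\mathcal P$, Morita theory [HA, §§4.8.4, 7.1.2] gives an equivalence
$$\mathrm{Fun}(\{1<\dots<k\},\mathrm{Mod}_R)\simeq\mathrm{Mod}_{N^{op}\otimes R},\qquad T\mapsto T(L)=\bigoplus_{x\in J}T_x.\tag{3.2}$$

For an object $P$ and $1\le a<b\le k+1$, let $P_{[a,b)}$ be the *interval diagram* that equals $P$ at the positions $a\le t<b$, with identity maps, and is zero elsewhere.

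Under (3.2), the summand $Ne_x\otimes R$ of the free module corresponds to the diagram $t\mapsto\operatorname{map}(L_x,h_t)\otimes R$. This is $R_{[b,k+1)}$ for $x=(0,b)$, and $\Sigma^{-1}R_{[a,b)}$ for $x=(a,b)$ with $a\ge1$. Thus free modules correspond to sums of shifts of diagrams $R_{[a,b)}$, and every such sum corresponds to a retract of a free module.

**Lemma 3.1.** *If $T$ is $d$-bounded, then $\pi_*T(L)$ has projective dimension $\le d$ over $\pi_*(N^{op}\otimes R)$.*

*Proof.* Suppose first that $d=0$. We claim that the diagram $M=(\pi_*T_t)_t$ is a sum of interval diagrams on projective $\Lambda$-modules.

Let $a$ be minimal with $M_a\ne0$. Let $M'\subseteq M$ be the subdiagram with $M'_t=\operatorname{im}(M_a\to M_t)$ for $t\ge a$. The modules $M'_t$ are projective, so the surjections $M'_t\to M'_{t+1}$ split. Hence $M'$ is a sum of diagrams $P_{[a,b)}$ with $P$ projective and $b$ varying.

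Each inclusion $M'_t\subseteq M_t$ splits, because its cokernel is projective. For diagrams that vanish before position $a$, a map to $P_{[a,b)}$ is the same as a map to $P$ from the value at $b-1$. So each projection $M'\to P_{[a,b)}$ extends to $M$, and $M'$ is a direct summand of $M$. A complement vanishes at $a$ and again has projective kernels, images and cokernels. The claim follows by induction.

For each summand $P_{[a,b)}$ of $M$, realize $P$ by a retract $\mathbf P$ of a free $R$-module. With $T_{k+1}=0$ we have
$$[\mathbf P_{[a,b)},T]=\operatorname{Hom}_\Lambda\big(P,\pi_*\operatorname{fib}(T_a\to T_b)\big).$$
Since $P$ is projective, its inclusion in $\ker(M_a\to M_b)$ lifts to an element of this group. The resulting map $\bigoplus\mathbf P_{[a,b)}\to T$ is an equivalence. So $T(L)$ is a retract of a free module, which settles the case $d=0$.

Now let $d>0$. Choose a cofibre sequence of diagrams $T'\to Q\to T$ such that $Q(L)$ is free and $\pi_*Q(L)\to\pi_*T(L)$ is onto. Then
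$$0\to\pi_*T'_x\to\pi_*Q_x\to\pi_*T_x\to0$$
is exact for every $x\in J$, including $x=(0,a)$, where $T_x=T_a$.

For $1\le a<b\le k$, the long exact homotopy sequences of the maps $T'_a\to T'_b$, $Q_a\to Q_b$ and $T_a\to T_b$ therefore form a short exact sequence of acyclic complexes. The cycles in such a sequence again form short exact sequences. Up to shift, these cycles are the kernels, images and cokernels in the definition of boundedness. For $Q$ they are free. Hence $T'$ is $(d-1)$-bounded, and the lemma follows by induction. ∎

### 3.2. The stem of $N^{op}\otimes R$

**Lemma 3.2.** *There is an algebra $\widetilde N$ in $\mathrm{Fil}$ with $|\widetilde N|=N$ such that $\widetilde N^j=0$ for $j>0$, $\widetilde N^j=N$ for $j<0$, and $\widetilde N^0\to N$ is the inclusion of $\bigoplus_{x\le y}e_yNe_x$. For every $R$ we have $W(N^{op}\otimes R)\simeq\widetilde N^{op}\otimes A$, and the $m$-stem of $N^{op}\otimes R$ is $\widetilde N^{op}\otimes B$.*

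*Proof.* Let $L_x^\flat\in\mathrm{Fun}(J^{op},\mathcal P)$ be the left Kan extension of $L_x$ from the point $x$. It equals $L_x$ on $\{z\le x\}$ and is zero elsewhere. Then $\operatorname{map}(L_x^\flat,L_y^\flat)$ is $\operatorname{map}(L_x,L_y)$ if $x\le y$, and zero otherwise. The colimit functor sends $L_x^\flat$ to $L_x$. It induces a ring map $N_0=\operatorname{End}(\bigoplus L_x^\flat)\to N$, which is the stated inclusion.

Let $C\tau\in\mathrm{Fil}$ be $S$ in filtration $0$ and zero elsewhere. It is a commutative algebra [L, §3.2]. Define $\widetilde N$ as the pullback of algebras
$$\widetilde N=(N\otimes\mathbb S^0)\times_{N\otimes C\tau}(N_0\otimes C\tau).$$
It has the stated filtration stages and realization.

By (3.1), the filtered spectrum $\widetilde N$ is a finite sum of copies of $\mathbb S^0$ and $\mathbb S^{-1}$. Hence $\widetilde N^{op}\otimes A$ is a sum of copies of $A$ and $A[-1]$. It is therefore Whitehead, and its realization is $N^{op}\otimes R$. For the same reason, tensoring with $\widetilde N^{op}$ commutes with $\tau_{\le m-1}$. ∎

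Each map in $\Delta(h)$ has the form $L_x\to\Sigma^\epsilon L_y$, where either $\epsilon=1$, or $\epsilon=0$ and $x\le y$. View it as an element of $\pi_0(S^\epsilon\otimes e_yNe_x)$. In both cases $e_y\widetilde N^{-\epsilon}e_x=e_yNe_x$, so this element lifts uniquely to a homotopy class
$$\mathbb S^0\to\mathbb S^\epsilon\otimes e_y\widetilde Ne_x.$$
These lifts do not involve $R$.

Let $C$ be a filtered algebra and $Y$ an $(\widetilde N,C)$-bimodule. Acting by the lifts gives maps $e_xY\to(e_yY)[\epsilon]$. They form a diagram $\widetilde\Delta(Y)$ in $\operatorname{Ho}\mathrm{Mod}_C$. This construction commutes with realization and with extension of scalars in $C$.

Apply it to the $(\widetilde N,A)$-bimodule $Y=W(T(L))$. The objects $e_xY$ are Whitehead, and $\widetilde\Delta(Y)$ realizes to $\Delta(T)$. Since $W$ is fully faithful, $\widetilde\Delta(Y)\cong W\Delta(T)$, where suspensions are identified by (2.1). Now extend scalars from $A$ to $B$. By Lemma 3.2, $Y\otimes_AB=\Phi_{N^{op}\otimes R}(T(L))$. Therefore
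$$\widetilde\Delta\big(\Phi_{N^{op}\otimes R}(T(L))\big)\cong\Phi_R\Delta(T).\tag{3.3}$$

### 3.3. Proof of Theorem B

Identify the $m$-stems of $R$ and $R'$ with a single algebra $B$. By Proposition 2.1,
$$F=\Phi_{R'}^{-1}\Phi_R\colon\mathcal D_{\le d}(R)\to\mathcal D_{\le d}(R')$$
is an equivalence, and it comes from an equivalence of homotopy $(m-d)$-categories. The isomorphism $\pi_*F\cong\pi_*$ comes from $\underline\pi_0\Phi=\pi_*$. We define $F\Sigma\cong\Sigma F$ by using (2.1) for both rings.

Let $T$ be a $d$-bounded diagram of $R$-modules. By Lemmas 3.1 and 3.2,
$$Y=\Phi_{N^{op}\otimes R}(T(L))\in\mathcal M_d(\widetilde N^{op}\otimes B).$$
The algebra $\widetilde N^{op}\otimes B$ is also the $m$-stem of $N^{op}\otimes R'$. Apply Proposition 2.1 to that ring spectrum. By (3.2), we obtain a diagram $T'$ of $R'$-modules with $Y\simeq\Phi_{N^{op}\otimes R'}(T'(L))$. Using (3.3) twice gives
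$$\Phi_R\Delta(T)\cong\widetilde\Delta(Y)\cong\Phi_{R'}\Delta(T').$$
Applying $\underline\pi_0$ shows that $T'$ is $d$-bounded. Hence $F\Delta(T)\cong\Delta(T')$. The same argument applies to $F^{-1}$. ∎

## 4. The class $\Gamma_R$: proof of Theorem A(1)–(3)

Let $\Lambda=\pi_*R$ be $n$-sparse. Let $\mathrm{Fil}_n$ and $\mathrm{Gr}_n$ be the categories of spectra filtered, respectively graded, by $n\mathbb Z$. They carry Day convolution and the $t$-structures given by the formulas of §2. The restriction functors
$$\mathrm{Fil}\xrightarrow{\ r\ }\mathrm{Fil}_n\xrightarrow{\ U\ }\mathrm{Gr}_n$$
are $t$-exact. They have symmetric monoidal left adjoints $\iota$ and $\lambda$, given by
$$(\iota X)^j=X^{n\lceil j/n\rceil},\qquad(\lambda X)^j=\bigoplus_{i\ge j}X^i.$$

Put $V_R=rWR$. Then $\underline\pi_0V_R=\Lambda$ and $\underline\pi_sV_R=0$ for $0<s<n$. The next homotopy object $\underline\pi_nV_R$ is the shifted bimodule $D=\Lambda[-n]$, with $D_j=\Lambda_{j+n}$ and the Koszul sign rule. It depends only on $\Lambda$.

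### 4.1. Definition

An *extension* of $\Lambda$ by a graded bimodule $M$ is an algebra $G$ in $\mathrm{Gr}_n$ with identifications $\underline\pi_0G=\Lambda$ and $\underline\pi_nG=M$, and with no other homotopy objects. We use the standard classification of these by $k$-invariants. Equivalence classes of extensions correspond bijectively, and naturally in $M$, to elements of
$$\mathrm{THH}^{n+2}(\Lambda;M)=[\Lambda,\Sigma^{n+2}M]_{\Lambda\otimes\Lambda^{op}}.$$
Here $\Lambda$ is viewed as a discrete algebra in $\mathrm{Gr}_n$. Split extensions correspond to zero.

The classification combines two facts. Such extensions are square-zero and are classified by derivations [HA, Theorem 7.4.1.26]. The associative cotangent complex is the fibre of $\Lambda\otimes\Lambda\to\Lambda$ [HA, Theorem 7.3.5.1]. The ungraded case is treated in [DS].

Put $\mathrm{THH}^{n+2,-n}(\Lambda)=\mathrm{THH}^{n+2}(\Lambda;D)$. **Define $\Gamma_R$ to be the class of the extension $G_R=U\tau_{\le n}V_R$.**

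The dg ring $\Lambda$ is the sum of its homogeneous pieces, so $H\Lambda=|\lambda\Lambda|$ and $V_{H\Lambda}=\lambda\Lambda$. The unit $\Lambda\to U\lambda\Lambda$ splits the extension. Thus $\Gamma_{H\Lambda}=0$.

### 4.2. The class determines the $2n$-stem

**Proposition 4.1.** *Let $\pi_*R=\pi_*R'=\Lambda$ be $n$-sparse. Then the $n$-stems of $R$ and $R'$ are equivalent. If $\Gamma_R=\Gamma_{R'}$, then so are their $2n$-stems. Both equivalences induce the identity on $\Lambda$.*

*Proof.* By sparseness, the counit $\iota V_R\to WR$ is an equivalence. For $q\ge1$, the multiples of $n$ in $[j,\,j+qn-1]$ are the numbers $n\lceil j/n\rceil+in$ with $0\le i<q$. So the algebra map $WR\simeq\iota V_R\to\iota\tau_{\le(q-1)n}V_R$ identifies its target with the $qn$-stem. For $q=1$ the target is $\iota\Lambda$, which proves the first assertion.

For the second, put $C=\tau_{\le n}V_R$ and $C'=\tau_{\le n}V_{R'}$. It suffices to show that $C\simeq C'$. By hypothesis we may identify $UC$ and $UC'$ with a single extension $G$. The counits are algebra maps
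$$C\xleftarrow{\ \varepsilon\ }\lambda G\xrightarrow{\ \varepsilon'\ }C'.$$
We have $\underline\pi_0\lambda G=\Lambda$ and $\underline\pi_s\lambda G=0$ for $0<s<n$. Moreover
$$(\underline\pi_n\lambda G)_j=\pi_{j+n}G^j\oplus\pi_{j+n}G^{j+n}=\Lambda_{j+n}\oplus\Lambda_{j+n}.$$
The structure map $C^{j+n}\to C^j$ is the identity on $\pi_{j+n}$, and likewise for $C'$. Hence both $\varepsilon$ and $\varepsilon'$ induce the identity on $\underline\pi_0$ and the sum map on $\underline\pi_n$. In particular they have the same kernel $I$ on $\underline\pi_n$.

Choose a map $Z\to\lambda G$, with $Z$ a sum of objects $\Sigma^n\mathbb S^j$, whose image on $\underline\pi_n$ is $I$. Attach associative cells along it, forming the pushout of algebras
$$Q=\lambda G\sqcup_{\operatorname{Free}(Z)}\operatorname{Free}(0).$$
The usual filtration of such a pushout [SS, proof of Lemma 6.2] builds the cofibre of $\lambda G\to Q$ from the objects $\lambda G\otimes(\Sigma Z\otimes\lambda G)^{\otimes i}$ with $i\ge1$. This cofibre is therefore $(n+1)$-connective. So $\lambda G\to Q$ is an isomorphism on $\underline\pi_s$ for $s<n$, and $\underline\pi_nQ$ is a quotient of $(\underline\pi_n\lambda G)/I$.

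Both $\varepsilon$ and $\varepsilon'$ are null on $Z$, so both extend to algebra maps out of $Q$. Each maps $(\underline\pi_n\lambda G)/I$ isomorphically onto $D$. Hence the extensions induce equivalences $C\simeq\tau_{\le n}Q\simeq C'$. ∎

Parts (2) and (3) of Theorem A now follow from Theorem B, with $m=2n$ and $m=n$ respectively.

### 4.3. Comparison with Sagave's class

Let $\mathcal E$ be a small additive $\infty$-category whose mapping spaces have $\pi_i=0$ for $0<i<n$. Translation identifies $\pi_n(\operatorname{Map}(X,Y),f)$ with $D_{\mathcal E}(X,Y)=\pi_n(\operatorname{Map}(X,Y),0)$.

The simplices of dimension $\le n+1$ in the nerve of $\operatorname{Ho}\mathcal E$ can be lifted to $\mathcal E$, compatibly with faces. The lifted boundary of each $(n+2)$-simplex then gives an element of $D_{\mathcal E}$. These elements form a cocycle, whose class
$$o(\mathcal E)\in H^{n+2}(\operatorname{Ho}\mathcal E;D_{\mathcal E})$$
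is independent of the lifts. This is the usual primary obstruction to a section of $\mathcal E\to\operatorname{Ho}\mathcal E$; see [DKS] and the proofs of [S, Lemmas 5.8 and 5.9]. We use Sagave's orientations.

If an additive functor $f\colon\mathcal E\to\mathcal E'$ induces an equivalence of homotopy categories, then
$$f_*o(\mathcal E)=f^*o(\mathcal E').\tag{4.1}$$
Indeed, after passing to skeleta, $f$ carries a system of lifts to a system of lifts.

Let $\mathcal U\subseteq\mathrm{Mod}_R$ consist of the finite sums of modules $\Sigma^jR$ with $j\in n\mathbb Z$. Its homotopy category is the category $F(\Lambda,n)$ of finitely generated free $n$-sparse $\Lambda$-modules. By definition,
$$\mathrm{HML}^{n+2,-n}_{n\text{-sp}}(\Lambda)=H^{n+2}\big(F(\Lambda,n);\operatorname{Hom}_\Lambda(-,-\otimes_\Lambda D)\big).$$

**Lemma 4.2.** $o(\mathcal U)=\gamma_R$.

*Proof.* A $(j+1)$-simplex in the coherent nerve of a topological category consists of its faces together with a map from the $j$-cube to a mapping space. The boundary conditions on this map are conditions (iii) and (iv) of [S, Definition 5.2]. So Sagave's $n$-cube system is a system of lifts as above. His cocycle [S, Construction 5.7] is the one above, except that he changes basepoints by the isomorphisms $\sigma_f$ of [S, Proposition A.1] rather than by translation.

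These two changes of basepoint agree. The $\sigma_f$ are additive, natural for composition and invariant under paths, and $\sigma_0$ is the standard identification. Given $\xi\in\pi_n(\operatorname{Map}(X,Y),0)$, consider the class in $\pi_n(\operatorname{Map}(X,Y\oplus Y),(f,0))$ whose two projections are the constant class at $f$ and $\xi$. By naturality, $\sigma$ sends it to $(0,\xi)$. Its image under the fold map is the translate $f+\xi$. Hence $\sigma_f(f+\xi)=\xi$. ∎

For an extension $G$ of $\Lambda$ by $M$, let $\mathcal F(G)$ be the $\infty$-category of finite sums of the free $G$-modules on a sphere $S^j$ placed in weight $j\in n\mathbb Z$. Its homotopy category is $F(\Lambda,n)$, and $D_{\mathcal F(G)}=\operatorname{Hom}_\Lambda(-,-\otimes_\Lambda M)$. For $c\in\mathrm{THH}^{n+2,-n}(\Lambda)$, let $G_c$ be the corresponding extension and put
$$\rho(c)=o(\mathcal F(G_c)).$$

This map is additive. The extension by $D\oplus D$ with class $(c,c')$ maps to $G_c$, $G_{c'}$ and $G_{c+c'}$. On $\underline\pi_n$ these maps are the two projections and their sum. So (4.1) gives $\rho(c+c')=\rho(c)+\rho(c')$.

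Finally, $X\mapsto UrWX\otimes_{UV_R}G_R$ is an additive functor $\mathcal U\to\mathcal F(G_R)$. On $\operatorname{Map}(\Sigma^iR,\Sigma^jR)=\Omega^\infty\Sigma^{j-i}R$ it is the $n$-truncation map. It thus induces the identity on homotopy categories and on coefficients. By (4.1) and Lemma 4.2, $\rho(\Gamma_R)=\gamma_R$. This proves Theorem A(1). ∎

## 5. Optimality: proof of Theorem A(4)

Let $\Theta_m$ be the path algebra over $\mathbb F_p$ of the linearly oriented quiver with $m$ vertices, modulo all paths of length two. Number its simple right modules $S_1,\dots,S_m$ so that $S_1$ is projective and $S_{i-1}$ is the syzygy of $S_i$. The minimal resolution of $S_m$ shows that
$$\operatorname{pd}S_m=m-1,\qquad \operatorname{RHom}_{\Theta_m}(S_m,S_1)\simeq\Sigma^{1-m}\mathbb F_p.$$
Fix a nonzero map $\theta\colon S_m\to\Sigma^{m-1}S_1$ in $\mathcal D(\Theta_m)$.

Both examples below are triangular dg rings $\begin{pmatrix}K&M\\0&K'\end{pmatrix}$. A module over such a ring is a triple $(V,Y,\varphi)$, consisting of a $K$-module $V$, a $K'$-module $Y$ and a $K'$-linear map $\varphi\colon V\otimes^L_KM\to Y$.

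**Proposition 5.1.** *For every $m\ge1$ there is a ring spectrum $R$ such that $\Lambda=\pi_*R$ is $m$-sparse of global dimension $m$, but $\mathcal D(R)$ and $\mathcal D(\Lambda)$ are not equivalent as categories.*

*Proof.* We work with derived $(\mathbb F_p,\Theta_m)$-bimodules over $\mathbb Z$. The bimodule $E=\mathbb F_p\otimes_{\mathbb Z}^LS_m$ has $H_0E=S_m$ and $\tau_{\ge1}E=\Sigma S_m$. Let $M$ be the homotopy pushout of
$$E\longleftarrow\Sigma S_m\xrightarrow{\ \Sigma\theta\ }\Sigma^mS_1.$$
There is a cofibre sequence $\Sigma^mS_1\to M\to S_m$. As a sequence of right $\Theta_m$-modules it is split by the unit map $S_m\to E$. Let $\varphi\colon M\to\Sigma^mS_1$ be a right $\Theta_m$-linear retraction.

Put $R=\begin{pmatrix}\mathbb F_p&M\\0&\Theta_m\end{pmatrix}$. Its homotopy ring $\Lambda$ is a finite-dimensional $\mathbb F_p$-algebra concentrated in degrees $0$ and $m$. Up to shift, it has one simple module besides the $S_i$. The syzygy of that module is the sum of $S_m$ and a shift of $S_1$. Hence $\operatorname{gl.dim}\Lambda=m$.

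For an $R$-module $(V,Y,\psi)$, restricting $\psi$ along $E\to M$ gives a map $V\otimes^L_{\mathbb Z}S_m\to Y$. The fibre of its adjoint defines an exact functor
$$\Psi\colon\mathcal D(R)\to\mathcal D(\mathbb Z),\qquad\Psi(V,Y,\psi)=\operatorname{fib}\big(V\to\operatorname{RHom}_{\Theta_m}(S_m,Y)\big).$$

Take $X=(\mathbb F_p,\Sigma^mS_1,\varphi)$. The map $E\to\Sigma^mS_1$ is nonzero, since it restricts to $\Sigma\theta$. Its adjoint $\mathbb F_p\to\Sigma\mathbb F_p$ is therefore nonzero in $\mathcal D(\mathbb Z)$. So $\Psi X\simeq\mathbb Z/p^2$, and $p\cdot\mathrm{id}_X\ne0$.

On the other hand, $\mathcal D(\Lambda)$ is $\mathbb F_p$-linear. Every equivalence between additive categories is additive, so the two categories are not equivalent. ∎

Taking $m=n$ shows that the bound in Theorem A(3) is optimal. Taking $m=2n$ gives an $n$-sparse ring $\Lambda$ of global dimension $2n$. Here $\Lambda$ lives in weights $2n\mathbb Z$ and $D$ lives in weights $n+2n\mathbb Z$, so $\mathrm{THH}^{n+2,-n}(\Lambda)=0$. Thus $\Gamma_R=\Gamma_{H\Lambda}$, and the bound in A(2) is optimal. By Proposition 4.1, the bound in Theorem B is optimal as well.

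**Proposition 5.2.** *For every $n\ge2$ there is a ring spectrum $R$ such that $\Lambda=\pi_*R$ is $n$-sparse of global dimension $n+1<2n$ and $\gamma_R=0$, but no equivalence $\mathcal D(R)\simeq\mathcal D(\Lambda)$ commutes with $\Sigma$.*

*Proof.* We work over $\mathbb F_2$. Put $\Theta=\Theta_{n+1}$ and $K=\mathbb F_2[u^{\pm1}]$ with $|u|=n$. Let $E=K[t]/(t^2)$ with $|t|=0$. Make $E$ a $K$-bimodule by letting $u$ act by $u$ on the right and by $(1+t)u$ on the left. The sub-bimodule $Kt$ and the quotient $E/Kt$ are both the standard bimodule $K$.

Let $M$ be the homotopy pushout of $(K,K\otimes\Theta)$-bimodules
$$E\otimes S_{n+1}\longleftarrow Kt\otimes S_{n+1}\xrightarrow{\ \theta\ }K\otimes\Sigma^nS_1,$$
and put $R=\begin{pmatrix}K&M\\0&K\otimes\Theta\end{pmatrix}$. The cofibre sequence $K\otimes\Sigma^nS_1\to M\to K\otimes S_{n+1}$ splits as a sequence of right modules. Choose a retraction $\varphi\colon M\to K\otimes\Sigma^nS_1$.

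The two summands of $H_*M$ are cut out by idempotents of $\Theta$, so they are sub-bimodules. On each of them the left and right actions of $u$ agree. Hence $\Lambda=\Lambda_0[u^{\pm1}]$ with $u$ central, where
$$\Lambda_0=\begin{pmatrix}\mathbb F_2&S_{n+1}\oplus S_1\\0&\Theta\end{pmatrix}.$$
As before, the global dimension is $n+1$.

The splitting gives a map $H_0M\to M$ in $\mathcal D(\Theta)$ that induces the identity on $H_0$. Together with the inclusions $\mathbb F_2\to K$ and $\Theta\to K\otimes\Theta$, it defines a ring map $H\Lambda_0\to R$ that is an isomorphism on $\pi_0$. Extension of scalars maps the ordinary category of finitely generated free $\Lambda_0$-modules to $\mathcal U$. This functor is an equivalence on homotopy categories, because $u$ is a unit of degree $n$. So $\gamma_R=0$ by (4.1) and Lemma 4.2.

In $\mathcal D(\Lambda)$, multiplication by $u$ gives $\Sigma^nX\cong X$ for every $X$. We show that this fails for the $R$-module $X=(K,K\otimes\Sigma^nS_1,\varphi)$.

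An $R$-module with components $V$ and $Y$ gives, functorially, a right $K$-linear map
$$\psi\colon H_*V\otimes_KE\to H_*\operatorname{RHom}_\Theta(S_{n+1},Y).$$
For $X$ this is a map $\psi\colon E\to K$ with $\psi(t)=1$. An isomorphism $\Sigma^nX\cong X$ would induce degree $n$ automorphisms of $H_*V=K$ and of the target $K$, compatible with $\psi$. Over $\mathbb F_2$, both must be multiplication by $u$. Compatibility then says that $\psi(u\cdot1)=\psi(1)u$. But
$$\psi(u\cdot 1)=\psi\big((1+t)u\big)=\psi(1)u+u,$$
a contradiction. ∎

Since $\gamma_{H\Lambda}=\rho(0)=0$, this completes the proof of Theorem A.

## 6. Proof of Corollary C

(1) The graded rings $\mathbb Z[u^{\pm1}]$ and $\mathbb Z_{(2)}[u^{\pm1}]$ are $2$-sparse of global dimension $1$. Apply Theorem A(3).

For (2) and (3), take $n=2$. Let $\Lambda=\Bbbk[x_1,\dots,x_s]$, where $\Bbbk\subseteq\mathbb Q$ and the $x_i$ have even degree. In $\mathrm{Gr}_2$ we have
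$$\Lambda\simeq H\Bbbk\otimes F_1\otimes\dots\otimes F_s,$$
where $F_i$ is the free associative algebra on a sphere $Z_i=S^{|x_i|}$ placed in weight $|x_i|$. The bimodule $F_i$ is the cofibre of a map $F_i\otimes Z_i\otimes F_i\to F_i\otimes F_i$.

Tensor these resolutions together. It follows that $\mathrm{THH}^{4,-2}(\Lambda)$ has a finite filtration whose quotients are subquotients of sums of the ungraded groups $\mathrm{THH}^{4-i}(\Bbbk;D_j)$, with $0\le i\le s$.

For a $\Bbbk$-module $M$ we have $\mathrm{THH}^i(\Bbbk;M)=\operatorname{Ext}^i_{\mathbb Z}(\mathrm{THH}(\mathbb Z),M)$. By Bökstedt [B], the groups $\mathrm{THH}_i(\mathbb Z)$ for $0\le i\le4$ are $\mathbb Z,0,0,\mathbb Z/2,0$. Hence
$$\mathrm{THH}^2(\Bbbk;M)=0,\qquad\mathrm{THH}^3(\Bbbk;M)=\operatorname{Hom}(\mathbb Z/2,M),\qquad\mathrm{THH}^4(\Bbbk;M)=M/2M.$$

(2) If $\frac12\in\Bbbk$ and $s\le2$, all these groups vanish, so $\Gamma_R=0$. Since $\operatorname{gl.dim}\Lambda\le3<4$, Theorem A(2) applies to $R$ and $H\Lambda$.

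(3) For $\Lambda=\mathbb Z[u]$, the calculation shows that $\mathrm{THH}^{4,-2}(\Lambda)$ has at most two elements. By [S, Proposition 8.9 and the proof of Proposition 8.15], $\gamma_{ku}\neq0$. Hence $\rho$ is injective. So $\Gamma_R=0$ if $\gamma_R=0$, and $\Gamma_R=\Gamma_{ku}$ otherwise. Since $\operatorname{gl.dim}\Lambda=2<4$, Theorem A(2) applies. ∎
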